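# The Conway knot has positive stable slice genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the connected sum of $k$ copies of the Conway knot has smooth slice genus at least $k/6$. Every nontrivial generalised Conway knot $C_{r,n}$ satisfies a similar linear bound, which proves a conjecture of Golla and Pinzón-Caicedo. For each $r\ge2$, the knots $C_{r,n}$ with $n\ge1$ are linearly independent in the rational concordance group. The proofs use no computer calculation.

## 1. Introduction

Manifolds and surfaces are smooth, compact and oriented. We write $g_4$ for the slice genus and $g_{st}(K)=\lim_k g_4(\#^kK)/k$ for Livingston's stable slice genus [L].

### Previous results

The Conway knot $C$ is topologically slice and is a positive mutant of a ribbon knot. Piccirillo [P] proved that it is not slice; Grlj [Gr] has given another proof. The strongest results known to us are the following.

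* Donatone, Kegel, Lewark and Truöl [DKLT] proved that $C$ has infinite concordance order, using Rasmussen invariants of satellites.
* Independently, Golla and Pinzón-Caicedo [GP] proved that the generalised Conway knots $C_{2,n}$, $n\neq0$, have infinite order. These include $C=C_{2,1}$. They used the Heegaard Floer correction term $d$ of the 4-fold branched cover. They conjectured infinite order for the whole family $C_{r,n}$, and predicted that the correction term of some $2^j$-fold cover would detect it.

Both proofs use computer calculations. They give $g_4(\#^kC)\ge1$, and we know of no better lower bound in the literature.

The knot $C_{r,n}$ is trivial if $n=0$ or $-2\le r\le1$. Also $C_{r,n}=C_{-r-1,n}$, and the mirror image of $C_{r,n}$ is $C_{r,-n}$ (see [OS2]). So it suffices to consider $r\ge2$ and $n\ge1$.

### New results

**Theorem A.** *For every $k\ge1$ we have $g_4(\#^kC)\ge k/6$. In particular $g_{st}(C)\ge1/6$.*

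Since $C$ has unknotting number one, $g_4(\#^kC)\le k$. So linear growth is optimal, although we do not determine the exact constant. Theorem A is the case $r_i=2$, $n_i=1$, $B=B^4$, $p=7$ of the next theorem.

**Theorem B.** *Let $K=C_{r_1,n_1}\#\cdots\#C_{r_k,n_k}$, where $r_i\ge2$, $n_i\ge1$, and the summands are oriented arbitrarily. Let $B$ be a rational homology ball with boundary $S^3$, and let $p>3\max r_i$ be a prime not dividing $|H_1(B;\mathbb Z)|$. Then every connected properly embedded surface in $B$ with boundary $K$ has genus at least $k/(p-1)$.*

Thus every nontrivial $C_{r,n}$ has positive stable slice genus, and hence infinite order. This proves the conjecture of [GP]. The next theorem confirms their prediction about correction terms and gives linear independence. Write $\Sigma_q(K)$ for the $q$-fold cyclic branched cover.

**Theorem C.** *Fix $r\ge2$.*

1. *$d(\Sigma_q(C_{r,n}))\ge2$ for all $n\ge1$ and all integers $q>3r$.*
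2. *No nontrivial integer linear combination of $C_{r,1},C_{r,2},C_{r,3},\dots$ is slice in a rational homology ball.*

In particular, no nonzero multiple of the Conway knot is rationally slice.

### Method and credit

As in [GP], we lift an unknotting curve to obtain a definite filling of a branched cover. We then take two further steps.

First, for $q>3r$, three of the lifts form the Borromean rings (Section 3). The idea of looking for such a sublink was suggested by the work of Gorsky, Lidman, Liu and Moore [GLLM].

Second, this sublink makes the Bauer–Furuta map of the filling null-homotopic once all group actions are forgotten. Each summand of $K$ therefore raises a filtration in the equivariant theory of Baraglia and Hekmati [BH], while a surface of genus $g$ allows a total rise of at most $(p-1)g$ (Section 4). The use of an equivariant Euler class to bound genus comes from [BH].

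The independence proof (Section 5) follows the argument of Nozaki, Sato and Taniguchi [NST] for surgeries on knots.

## 2. The knots and their branched covers

Draw braids from left to right, with strands numbered from the top. Braids act on the right on tuples of group elements. The generator $\sigma_i$ acts on entries $i,i+1$ by
$$(a,b)\sigma=(aba^{-1},a),\qquad (a,b)\sigma^{-1}=(b,b^{-1}ab).$$
This is the Wirtinger rule for meridians. It preserves the ordered product of the entries, and $\sigma^2$ applies $h\mapsto(ab)h(ab)^{-1}$ to both entries.

Let $T(a,b)$ be the four-ended tangle obtained from the 4-braid $\sigma_1^a\sigma_3^{-b}$ by joining the second and third endpoints on each side. Place in a row the tangle $T(r,r+1)$, the tangle $T(r+1,r)$, and the tangle consisting of two vertical strands. Connect them cyclically, that is, take the numerator closure of their sum. The result is a connected sum of the closures of the 2-braids $\sigma^{-1}$ and $\sigma$, so it is an unknot $U$.

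Let $c$ be a small circle around the two vertical strands. These are oppositely oriented, so $\operatorname{lk}(U,c)=0$. The knot $C_{r,n}$ is the image of $U$ after $(-1/n)$-surgery on $c$. This is the usual diagram [GP, OS2]: the pretzel link $P(r,-r-1,-r,r+1)$ with a region of $2n$ half-twists inserted.

The preimage of $c$ in $\Sigma_q(U)=S^3$ is a link $L=\bigcup_{i\in\mathbb Z/q}c_i$. We number its components so that a generating deck transformation sends $c_i$ to $c_{i+1}$.

**Lemma 1.** *With the framings lifted from the zero framing of $c$, the linking matrix $\Lambda$ of $L$ is zero.*

*Proof.* The matrix $\Lambda$ is symmetric and circulant. Reflection in the page, followed by rotation through $\pi$ in the page, preserves $U$ and $c$. This symmetry lifts to an orientation-reversing diffeomorphism of $\Sigma_q(U)$ that preserves the framed link $L$. The lift permutes the components by a map $i\mapsto\pm i+i_0$, and it either preserves all their orientations or reverses all of them. Hence $\Lambda=-\Lambda$. ∎

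**Theorem 2.** *If $r\ge2$ and $q>3r$, then $L$ contains the Borromean rings as a sublink.*

We prove this in Section 3. The following definition records what it gives us.

**Definition.** A knot $K$ is *$q$-Borromean* if it is obtained from an unknot $U$ by $(-1)$-surgery on every component of an unlink $J\subset S^3\setminus U$, where:

* each component of $J$ has linking number zero with $U$;
* the framed preimage $\widetilde J\subset\Sigma_q(U)=S^3$ has linking matrix $-I$ and contains the Borromean rings.

Take $J$ to be $n$ parallel copies of $c$. Lemma 1 and Theorem 2 then give the following.

**Corollary 3.** *$C_{r,n}$ is $q$-Borromean whenever $r\ge2$, $n\ge1$ and $q>3r$.*

For a $q$-Borromean knot $K$, let $X$ be $B^4$ with 2-handles attached along $\widetilde J$. It is the $q$-fold cover of the trace of the surgery on $J$, branched along a standard disk in $B^4$ bounded by $U$. So $\mathbb Z/q$ acts on $X$ and permutes its 2-handles. The intersection form is $-I$, and $\partial X=\Sigma_q(K)$ is an integer homology sphere.

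Attaching the three Borromean handles first gives a decomposition
$$X=X_{\rm Bor}\cup_P W. \tag{1}$$
Here $P=\Sigma(2,3,5)$ is $(-1,-1,-1)$-surgery on the Borromean rings, and $W$ is a negative definite cobordism from $P$ to $\Sigma_q(K)$. This decomposition need not be equivariant.

## 3. Proof of Theorem 2

We compute the group of a three-component sublink, keeping track of meridians.

Let $e=2s$ be the even member of $\{r,r+1\}$, and let $o$ be the odd member. Rotation about a vertical axis in the page interchanges the positions of the two tangles. We may therefore assume that $T(e,o)$ comes first and $T(o,e)$ second.

### Step 1. The Wirtinger presentation

At the left of the braid in $T(a,b)$, write the meridians as $(x,u,u^{-1},w^{-1})$. Define $x_j,w_j$ by
$$(x,u)\sigma^j=(x_j,x_{j-1}),\qquad (w,u)\sigma^j=(w_j,w_{j-1}).$$
The meridians at the right are then $(x_a,x_{a-1},w_{b-1}^{-1},w_b^{-1})$. So, given the *input* $(x,w)$, the tangle contributes a generator $u$ and the relation $x_{a-1}=w_{b-1}$. Its *output* is $(x_a,w_b)$, and $x_aw_b^{-1}=xw^{-1}$. This description is symmetric under exchanging $(x,a)$ with $(w,b)$.

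Let $(x,w)$ be the input of $T(e,o)$ and let $(x',w')$ be its output. This is also the input of $T(o,e)$, whose output we call $(x'',w'')$. Draw $c$ so that it passes over both vertical strands and then under both. For a suitably oriented meridian $m$ of its overpassing arc,
$$w=mxm^{-1},\qquad w''=mx''m^{-1}. \tag{2}$$
Two crossing relations remain. One eliminates the other arc of $c$, and we omit the last as the redundant Wirtinger relation. Thus (2) and the two tangle relations present $G=\pi_1(S^3\setminus(U\cup c))$.

### Step 2. A change of generators

In the first tangle put $\alpha=xu$, $\gamma=wu$ and $z=xw^{-1}$. Set $\mu_0=zm$ and $\nu_0=m^{-1}$. For $\xi\in\{\mu,\nu\}$ and $0\le j<e$, define
$$\xi_{j+1}=x^{-1}\xi_jx\quad(j\text{ even}),\qquad \xi_{j+1}=u^{-1}\xi_ju\quad(j\text{ odd}).$$
Put $z_j=\mu_j\nu_j$, so that $z_0=z$. Since $\gamma^{-1}=\alpha^{-1}z$, we have $\gamma^{-i}\alpha^i=z_2z_4\cdots z_{2i}$ for $i\le s$. Put
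$$O=z_1z_3\cdots z_{e-1},\qquad Q=\gamma^{-s}\alpha^s=z_2z_4\cdots z_e=u^{-1}Ou.$$
We rewrite the tangle relation $x_{e-1}=w_{o-1}$ in the form $u=Dx$.

*If $r$ is even*, then $o=e+1$ and the relation is $\alpha^su\alpha^{-s}=\gamma^sw\gamma^{-s}$. This says $QuQ^{-1}=z^{-1}x$, or $QO^{-1}u=z^{-1}x$. So
$$D=OE^{-1},\qquad\text{where } E=z_0z_2\cdots z_r,\quad O=z_1z_3\cdots z_{r-1}. \tag{3}$$

*If $r$ is odd*, then $o=e-1$ and the relation is $\alpha^su\alpha^{-s}=\gamma^{s-1}w\gamma^{1-s}$. Equivalently, $\alpha^sx^{-1}\alpha^{1-s}=\gamma^su^{-1}\gamma^{1-s}$, or $uQ=\gamma^{1-s}\alpha^{s-1}x$. Since $uQ=Ou$, we get
$$D=O^{-1}E,\qquad\text{where } E=z_2z_4\cdots z_{r-1},\quad O=z_1z_3\cdots z_r. \tag{4}$$

Now eliminate $u,w,m$. The first tangle, together with $m$, contributes the generators $x,\mu_j,\nu_j$ $(0\le j\le e)$ and the relations
$$x\xi_{j+1}x^{-1}=\begin{cases}\xi_j&j\text{ even},\\ D^{-1}\xi_jD&j\text{ odd}.\end{cases} \tag{5}$$
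The map $h\mapsto\alpha^{-s}h\alpha^s$ sends $(x',\mu_0,\nu_0)$ to $(x,\mu_e,\nu_e)$.

By the symmetry in Step 1, the same calculation applies to the second tangle with $(x^*,w^*,m^*)=(w',x',m^{-1})$. It gives starred generators and a starred copy of (5). The relations (2) become
$$\mu_0\,x\nu_0x^{-1}=1,\qquad \mu_e^*\,x^*\nu_e^*(x^*)^{-1}=1, \tag{6}$$
where the second has been conjugated using $(\alpha^*)^s$.

Finally, replace every starred generator $h$ by $\alpha^{-s}h\alpha^s$. The relations among starred generators are unchanged, and the relations joining the two tangles become
$$x^*=z_e^{-1}x,\qquad \mu_0^*=\nu_e^{-1}\mu_e^{-1}\nu_e,\qquad \nu_0^*=\nu_e^{-1}. \tag{7}$$
So $G$ is presented by (5), its starred copy, (6) and (7).

### Step 3. Passing to the cover

The group $\pi_1(S^3\setminus L)$ is the kernel of the map $G/\langle\!\langle x^q\rangle\!\rangle\to\mathbb Z/q$ that sends $x,x^*$ to $1$ and the other generators to $0$. Since $x^*$ is conjugate to $x$, we may add the relation $(x^*)^q=1$.

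Apply the Reidemeister–Schreier method. For unstarred and starred elements respectively, write
$$h[i]=x^ihx^{-i},\qquad h^*[i]=x^e(x^*)^i\,h^*\,(x^*)^{-i}x^{-e}\qquad(i\in\mathbb Z/q).$$
By (7), for $0\le i\le q$ we have
$$x^e(x^*)^i=R_i^{-1}x^{e+i},\qquad R_i=z_e[e+i-1]\cdots z_e[e+1]\,z_e[e].$$
So the elements $\xi_j^*[i]$ differ from the usual Schreier generators only by conjugation by words in the unstarred generators. We may therefore use $\xi_j[i]$ and $\xi_j^*[i]$ as generators. The relations are $R_q=1$, the relations
$$\xi_{j+1}[i+1]=\begin{cases}\xi_j[i]&j\text{ even},\\ D[i]^{-1}\xi_j[i]D[i]&j\text{ odd},\end{cases} \tag{8}$$
their starred copies, and
$$\mu_0[i]\nu_0[i+1]=1,\qquad \mu_e^*[i]\nu_e^*[i+1]=1, \tag{9}$$
$$\nu_0^*[i]=R_i^{-1}\nu_e[e+i]^{-1}R_i,\qquad \mu_0^*[i]=(\nu_e[e+i]R_i)^{-1}\mu_e[e+i]^{-1}(\nu_e[e+i]R_i). \tag{10}$$

Call the sequence $\xi_0[i],\xi_1[i+1],\dots,\xi_e[i+e]$ a *thread born at time $i$*. At time $i+j$ it has *age* $j$ and *value* $\xi_j[i+j]$. Before birth we give it its initial value, and after age $e$ its final value. All values of a thread are conjugate. By (10), their inverses are conjugate to the values of the corresponding starred thread.

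Number the components of $L$ so that $\nu_0[i]$ is a meridian of $c_i$. By (9), $\mu_0[i]$ is a meridian of $c_{i+1}$. Put
$$L'=c_1\cup c_{r+1}\cup c_{2r}.$$
Its group is obtained by killing the meridians of all other components. This leaves six threads and their starred partners:

| thread | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| initial value | $\nu_0[2r]$ | $\mu_0[2r-1]$ | $\nu_0[r+1]$ | $\mu_0[r]$ | $\nu_0[1]$ | $\mu_0[0]$ |

Let $\zeta$ be this tuple of initial values.

Regard the birth times as integers in $[0,2r]$. If $0\le t\le3r$ and $0\le j\le r$, then $t-j$ differs from each birth time by at most $3r<q$. So no wrapping modulo $q$ occurs, and $z_j[t]$ is the product of the values of the threads of age exactly $j$ at time $t$.

Consequently (8) simply defines the values at time $t+1$ in terms of those at time $t$. All threads have their final values by time $3r+1$.

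### Step 4. Solving the recursion

We claim that the tuple of final values is $\zeta\beta$, where
$$\beta=\sigma_5^{\ell}\sigma_4^2\sigma_3^{\ell}M\sigma_1^{\ell},\qquad M=\sigma_2^{\epsilon}\sigma_3^2\sigma_2^{-2-2\epsilon}\sigma_1^2\sigma_2^{\epsilon}. \tag{11}$$
Here $(\epsilon,\ell)=(1,r)$ if $r$ is even, and $(\epsilon,\ell)=(-1,1-r)$ if $r$ is odd.

We keep the six current values in a list whose order is allowed to change. In the step from $t$ to $t+1$, only the threads occurring in $O[t]$ change value. Nothing changes at $t=0$ or $t=3r$.

In the tables below, a string such as 46 under $E[t]$ or $O[t]$ is the ordered product of the current values of those threads. In a row covering a range of times, the order, $E[t]$ and $O[t]$ refer to the first step. The two threads then exchange roles at each step, and the braid shown is the total for the range.

**Even $r$.** By (3), each factor $h$ of $O$ becomes $EO^{-1}hOE^{-1}$. Suppose the factors of $E$ immediately precede those of $O$ in the list. Then the step is realised by a negative full twist on the $O$-block, followed by moving that block to the left of the $E$-block using positive generators. For $r\ge4$ this gives:

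| $t$ | order before | $E[t]$ | $O[t]$ | braid |
|---|---|---|---|---|
| $1,\dots,r-1$ | 123456 | 5 | 6 | $\sigma_5^{r-1}$ |
| $r$ | 123465 | 46 | 5 | $\sigma_5\sigma_4$ |
| $r+1$ | 123546 | 35 | 4 | $\sigma_4\sigma_3$ |
| $r+2,\dots,2r-2$ | 124356 | 4 | 3 | $\sigma_3^{r-3}$ |
| $2r-1$ | 123456 | 23 | 4 | $\sigma_3\sigma_2$ |
| $2r$ | 142356 | 14 | 23 | $\sigma_3^{-2}\sigma_2\sigma_1\sigma_3\sigma_2$ |
| $2r+1$ | 231456 | 23 | 1 | $\sigma_2\sigma_1$ |
| $2r+2,\dots,3r-1$ | 123456 | 1 | 2 | $\sigma_1^{r-2}$ |

For $r=2$ the last row is empty, and rows three to five are replaced by the single step $t=3$. That step starts from the order 123546, has $E=235$ and $O=4$, and is realised by $\sigma_4\sigma_3\sigma_2$. This equals the product of the three replaced braids with $r=2$.

The final order is 123456. The total braid is $\sigma_5^r\sigma_4^2\sigma_3^rM\sigma_1^r$, with
$$\begin{aligned}M&=\sigma_3^{-1}\sigma_2(\sigma_3^{-2}\sigma_2\sigma_3)\,\sigma_1\sigma_2^2\sigma_1^{-1}\\&=(\sigma_3^{-1}\sigma_2^2\sigma_3)\,\sigma_2^{-2}\,(\sigma_1\sigma_2^2\sigma_1^{-1})=\sigma_2\sigma_3^2\sigma_2^{-4}\sigma_1^2\sigma_2.\end{aligned}$$
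Here we used $\sigma_i\sigma_j^a\sigma_i^{-1}=\sigma_j^{-1}\sigma_i^a\sigma_j$ for $|i-j|=1$.

**Odd $r$.** By (4), each factor $h$ of $O$ becomes $E^{-1}OhO^{-1}E$. Suppose the $O$-block immediately precedes the $E$-block. Then the step is a positive full twist on the $O$-block, followed by moving it to the right of the $E$-block using negative generators.

| $t$ | order before | $O[t]$ | $E[t]$ | braid |
|---|---|---|---|---|
| $2,\dots,r$ | 123456 | 5 | 6 | $\sigma_5^{1-r}$ |
| $r+1$ | 123456 | 45 | empty | $\sigma_4^2$ |
| $r+2,\dots,2r-1$ | 123456 | 3 | 4 | $\sigma_3^{2-r}$ |
| $2r$ | 124356 | 24 | 3 | $\sigma_2^2\sigma_3^{-1}\sigma_2^{-1}$ |
| $2r+1$ | 132456 | 13 | 2 | $\sigma_1^2\sigma_2^{-1}\sigma_1^{-1}$ |
| $2r+2,\dots,3r-1$ | 213456 | 2 | 1 | $\sigma_1^{2-r}$ |

Nothing changes at $t=1$, and the final order is again 123456. The total braid is $\sigma_5^{1-r}\sigma_4^2\sigma_3^{1-r}M\sigma_1^{1-r}$, with
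$$M=(\sigma_3\sigma_2^2\sigma_3^{-1})\sigma_2^{-1}\sigma_1^2\sigma_2^{-1}=\sigma_2^{-1}\sigma_3^2\sigma_1^2\sigma_2^{-1}.$$
This proves (11). The same calculation applies to the starred threads.

### Step 5. A plat presentation

Call a 6-tuple $\eta$ *paired* if $\eta_1\eta_2=\eta_3\eta_4=\eta_5\eta_6=1$. Define $\eta^\dagger$ by
$$\eta_i^\dagger=(\eta_{i+1}\cdots\eta_6)^{-1}\eta_i^{-1}(\eta_{i+1}\cdots\eta_6).$$
Direct substitution shows that $(\eta\sigma_i)^\dagger=\eta^\dagger\sigma_i^{-1}$, and that $\eta^\dagger$ is paired exactly when $\eta$ is. Let a bar denote the automorphism $\sigma_i\mapsto\sigma_i^{-1}$ of the braid group.

By (10), the initial starred tuple is $(\zeta\beta)^\dagger$. The final starred tuple is therefore $(\zeta\beta)^\dagger\beta=(\zeta\beta\bar\beta)^\dagger$. Relations (9) say that $\zeta$ and this last tuple are paired. The relation $R_q=1$ says that the entries of $\zeta\beta$ have product $1$, which already follows from $\zeta$ being paired. Hence
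$$\pi_1(S^3\setminus L')=\langle\zeta_1,\dots,\zeta_6\mid \zeta\text{ and }\zeta\beta\bar\beta\text{ are paired}\rangle. \tag{12}$$
This is the standard presentation, on meridians, of the group of the plat closure of $\beta\bar\beta$.

### Step 6. Identifying the link

Commuting distant generators gives
$$\beta\bar\beta=(\sigma_5^{\ell}\sigma_4^2\sigma_3^{\ell}\sigma_5^{-\ell})\;M\sigma_4^{-2}\;(\sigma_1^{\ell}\sigma_3^{-\ell}\bar M\sigma_1^{-\ell}).$$
Two caps attached to a 4-braid form a rational tangle. By the usual flype, this tangle is unchanged when an occurrence of one outer generator of the 4-braid is replaced by the other outer generator. Twists of a single cap can also be removed.

Apply this to the first bracket, on strands 3 to 6. It may be replaced by $\sigma_4^2$. Apply it to the last bracket, on strands 1 to 4. It may be replaced by $\bar M$, and then by $M^{-1}$, because exchanging $\sigma_1$ and $\sigma_3$ turns the word $\bar M$ into $M^{-1}$. Since $\sigma_1$ and $\sigma_2$ commute with $\sigma_4$, we are left with the plat closure of
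$$\sigma_4^2M\sigma_4^{-2}M^{-1}=\sigma_2^{\epsilon}\,(\sigma_4^2\sigma_3^2\sigma_4^{-2}\sigma_3^{-2})\,\sigma_2^{-\epsilon}.$$
Strands 1, 2 and 6 serve only as closing arcs for strands 3, 4 and 5. So this link is the ordinary closure of the 3-braid $\sigma_2^2\sigma_1^2\sigma_2^{-2}\sigma_1^{-2}$, which is the Borromean rings.

Thus (12) gives an isomorphism from the group of $L'$ to the Borromean group, taking meridians to meridians. This group is freely indecomposable, so the exterior of $L'$ is irreducible and has incompressible boundary. The Borromean rings are hyperbolic, so the centraliser of a meridian in their group is a peripheral subgroup. The isomorphism therefore respects the peripheral structure.

By Waldhausen's theorem [W, Corollary 6.5], such an isomorphism is induced by a homeomorphism of the link exteriors. This homeomorphism preserves meridians, so it extends over $S^3$. The Borromean rings are amphichiral, so $L'$ is the Borromean rings. ∎

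## 4. The genus bound

By Corollary 3, Theorems A and B follow from the next result.

**Theorem 4.** *Let $p$ be an odd prime, and let $K_1,\dots,K_k$ be $p$-Borromean knots. Let $B$ be a rational homology ball with $\partial B=S^3$ and $p\nmid|H_1(B;\mathbb Z)|$. If $K=K_1\#\cdots\#K_k$ bounds a connected surface $F\subset B$ of genus $g$, then $k\le(p-1)g$.*

Write $\mathbb Z_p=\mathbb Z/p$ and $\mathbb G=S^1\times\mathbb Z_p$. Let $S^V$ denote the one-point compactification of a representation $V$.

### 4.1. Results used from Seiberg–Witten theory

Let $X$ be a connected spin$^c$ 4-manifold with $b_1(X)=0$, whose boundary components $Y_i$ are integer homology spheres. Let $H^+(X)$ be a maximal positive definite subspace of $H^2(X;\mathbb R)$. Put $a(X)=(c_1^2-\operatorname{sign}X)/8$.

**(SW1)** [M1, Kh] Each $Y_i$ has a finite $S^1$-spectrum $SWF(Y_i)$, whose $S^1$-fixed part is $S^0$. It is Spanier–Whitehead dual to $SWF(-Y_i)$. There is a stable $S^1$-map
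$$\Psi_X:S^{\mathbb C^{a(X)}}\longrightarrow S^{H^+(X)}\wedge\bigwedge_iSWF(Y_i).$$
On $S^1$-fixed parts it is induced by a linear injection with cokernel $H^+(X)$. For $P=\Sigma(2,3,5)$ we have $SWF(P)=S^{\mathbb C}$.

**(SW2)** [M2; see also KLS] Suppose $X=X'\cup_{Y'}W$, where $Y'=\partial X'$ and $W$ is a cobordism between connected homology spheres. Then $\Psi_X$ is, up to the appropriate suspensions, the composite of $\Psi_{X'}$ with the cobordism map of $W$.

**(SW3)** [BH, §§3–4; see also KPT] Suppose $\mathbb Z_p$ acts on $X$, preserving the orientation, each boundary component and the spin$^c$ structure. Choose an invariant metric and a lift of the action to the spinor bundles. A lift exists because central extensions of a cyclic group by $S^1$ split. Then the spectra, their duality, the map $\Psi_X$ and the description of its $S^1$-fixed part are all $\mathbb G$-equivariant. The space $\mathbb C^{a(X)}$ is replaced by a virtual complex representation of dimension $a(X)$ on which $S^1$ acts by scalar multiplication.

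We need neither an equivariant gluing theorem nor independence of the equivariant spectra from the metric.

### 4.2. A topological lemma

In this subsection cohomology has coefficients in $\mathbb F_p$.

**Lemma 5.** *Let $V_0$ and $H$ be real representations of $\mathbb Z_p$, with trivial $S^1$-action and $H^{\mathbb Z_p}=0$. Let $V,V'$ be complex representations of $\mathbb G$ of equal dimension, on which $S^1$ acts by scalar multiplication. Let*
$$\Phi:S^{V_0\oplus V}\to S^{V_0\oplus H\oplus V'}$$
*be a pointed $\mathbb G$-map with the following properties.*

1. *On $S^1$-fixed sets it is the inclusion $S^{V_0}\to S^{V_0\oplus H}$, up to homotopy and composition with $\mathbb Z_p$-maps of degree $\pm1$.*
2. *It is a composite of $k$ pointed $\mathbb Z_p$-maps between finite complexes, each of which induces zero on ordinary reduced cohomology.*

*Then $k\le\dim H$.*

*Proof.* The even-degree part of $H^*(B\mathbb G)$ is $\mathbb F_p[y,v]$, where $y$ and $v$ have degree two and come from $S^1$ and $\mathbb Z_p$ respectively. The representation $H$ is a sum of nontrivial complex characters, say $b$ of them. So its Euler class $\operatorname{eu}(H)$ is a nonzero multiple of $v^b$.

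Let $\tau,\tau'$ be the equivariant Thom classes of the source and target. Write $\Phi^*\tau'=f\tau$, with $f\in\mathbb F_p[y,v]$ of degree $2b$. Restriction to the $S^1$-fixed sets gives
$$f\cdot\operatorname{eu}(V)=\pm\operatorname{eu}(H)\operatorname{eu}(V').$$
Both $\operatorname{eu}(V)$ and $\operatorname{eu}(V')$ are products of factors $y+jv$, so they are nonzero and prime to $v$. Hence $f\ne0$ and $v^b$ divides $f$. Comparing degrees, $f$ is a nonzero constant times $v^b$. In particular, $f$ restricts to a nonzero element of $H^{2b}(B\mathbb Z_p)$.

Now forget the circle action. For a pointed $\mathbb Z_p$-complex $A$, the skeleta of $B\mathbb Z_p$ give a decreasing filtration $\mathcal F^j$ of the reduced Borel cohomology $\widetilde H^*_{\mathbb Z_p}(A)$. The associated spectral sequence has
$$E_2^{j,l}=H^j(\mathbb Z_p;\widetilde H^l(A)).$$
An equivariant map that is zero on ordinary reduced cohomology is zero on $E_2$, and hence on $E_\infty$. So it sends $\mathcal F^j$ into $\mathcal F^{j+1}$. By the second hypothesis, $f\tau=\Phi^*\tau'$ lies in $\mathcal F^k$. For a representation sphere, $\mathcal F^k=H^{\ge k}(B\mathbb Z_p)\,\tau$. Therefore $2b\ge k$. ∎

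### 4.3. The cover of the surface

The following is a standard argument of Casson and Gordon.

**Lemma 6.** *Let $B$ and $p$ be as in Theorem 4. Let $F\subset B$ be a connected surface of genus $g$ bounded by any knot $K$. There is a $p$-fold cyclic cover $N\to B$ branched along $F$, with $\partial N=\Sigma_p(K)$, such that*
$$H_1(N;\mathbb F_p)=0,\qquad b_3(N)=0,\qquad b_2(N)=2(p-1)g,\qquad H^2(N;\mathbb R)^{\mathbb Z_p}=0.$$

*Proof.* Let $A$ be the exterior of $F$. There is an exact sequence $0\to\mathbb Z\to H_1(A)\to H_1(B)\to0$, in which a meridian generates $\mathbb Z$. So $H_1(A;\mathbb F_p)=\mathbb F_p$, and there is a surjection $H_1(A)\to\mathbb Z$ that sends the meridian to an integer prime to $p$. Let $A_\infty$ and $A_p$ be the corresponding infinite and $p$-fold cyclic covers. Let $N$ be the branched cover that completes $A_p$.

Write $t$ for the generating deck transformation of $A_\infty$. The Milnor exact sequence shows that $t-1$ is surjective on $H_1(A_\infty;\mathbb F_p)$. Hence so is $t^p-1=(t-1)^p$. The Milnor sequence for $A_p$ now gives $H_1(A_p;\mathbb F_p)=\mathbb F_p$, generated by the meridian of the branch surface. Thus $H_1(N;\mathbb F_p)=0$.

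It follows that $b_1(N)=0$. Since $\partial N$ is connected, also $b_3(N)=0$. The formula for $b_2$ follows from $\chi(N)=p-(p-1)(1-2g)$. Finally, $H^2(N;\mathbb R)^{\mathbb Z_p}=H^2(B;\mathbb R)=0$. ∎

### 4.4. Proof of Theorem 4

Let $X_i$ be the filling of $Y_i=\Sigma_p(K_i)$ constructed in Section 2, and let $N$ be given by Lemma 6. Its boundary is the equivariant connected sum of the $Y_i$. Attach $k-1$ equivariant 3-handles to $-N$ along the connected sum spheres. This gives a manifold $N'$ with boundary $\bigsqcup(-Y_i)$, without changing $H_1$ or $H_2$. Put
$$Z=N'\cup X_1\cup\dots\cup X_k.$$
This is a closed 4-manifold with a $\mathbb Z_p$-action.

*The signature.* The second rational homology of $Z/\mathbb Z_p$ is generated by the 2-handles of the $X_i/\mathbb Z_p$. Their attaching circles have linking number zero with the branching unknots. So the branch surface is rationally null-homologous, and has self-intersection zero. The $G$-signature theorem gives
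$$\operatorname{sign}Z=p\operatorname{sign}(Z/\mathbb Z_p)=\sum_i\operatorname{sign}X_i.$$
Hence $\operatorname{sign}N'=0$. By Lemma 6, an invariant choice of $H=H^+(N')$ satisfies
$$\dim H=(p-1)g,\qquad H^{\mathbb Z_p}=0.$$

*Spin$^c$ structures.* On $X_i$ take the spin$^c$ structure whose first Chern class is $1$ on every 2-handle, with the handles oriented equivariantly. It is invariant, and $a(X_i)=0$.

Let $\pi:N'\to B'$ be the quotient map, and let $\widetilde F$ be the fixed surface in $N'$. Since $p$ is odd,
$$w_2(N')=\pi^*w_2(B')+(p-1)\operatorname{PD}[\widetilde F]=\pi^*w_2(B').$$
The manifold $B'$ is spin$^c$, and $H^2(B';\mathbb Z)$ is finite. So $N'$ has a spin$^c$ structure with torsion first Chern class. The number of such structures is $|\operatorname{Tors}H^2(N';\mathbb Z)|=|H_1(N;\mathbb Z)|$, which is prime to $p$. One of them is therefore invariant, and for it $a(N')=0$.

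These structures glue uniquely to an invariant spin$^c$ structure on $Z$. Fix an invariant metric that is a product near the $Y_i$, and a lift of the action. Use their restrictions on all the pieces.

*The maps.* By (SW1), (SW3) and duality, we have stable $\mathbb G$-maps
$$\Psi_{X_i}:S^{A_i}\to SWF(Y_i),\qquad \Psi_{N'}^\vee:\bigwedge_iSWF(Y_i)\to S^{H-A'},$$
where $A_i$ and $A'$ are virtual complex representations of dimension zero. Put
$$\Phi=\Psi_{N'}^\vee\circ(\Psi_{X_1}\wedge\dots\wedge\Psi_{X_k}).$$
After suspension, $\Phi$ is a map of the form considered in Lemma 5, and it satisfies the first hypothesis.

Now forget the $\mathbb Z_p$-action on $X_i$ and use the decomposition (1). By (SW2), $\Psi_{X_i}$ factors through
$$\Psi_{X_{\rm Bor}}:S^0\to SWF(P)=S^{\mathbb C}.$$
Every nonequivariant stable map $S^0\to S^2$ is null-homotopic. So $\Psi_{X_i}$ is null-homotopic once all group actions are forgotten.

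The smash product $\Psi_{X_1}\wedge\dots\wedge\Psi_{X_k}$ is the composite of the $k$ equivariant maps $1\wedge\dots\wedge\Psi_{X_i}\wedge\dots\wedge1$. Each of them is zero on ordinary reduced cohomology. Absorbing $\Psi_{N'}^\vee$ into the last one verifies the second hypothesis. Lemma 5 gives $k\le\dim H=(p-1)g$. ∎

## 5. Proof of Theorem C

Fix $r\ge2$ and $q>3r$, and put $Y_n=\Sigma_q(C_{r,n})$.

**Part 1.** By Corollary 3 and (1), there is a cobordism from $P$ to $Y_n$ with intersection form $-I$. The correction term does not decrease along such a cobordism, and $d(P)=2$ [OS1]. Hence $d(Y_n)\ge2$.

**Part 2.** Nozaki, Sato and Taniguchi [NST, Theorem 1.1 and Corollary 1.4] define an invariant $r_0(Y)\in(0,\infty]$ of oriented integer homology spheres with the following properties.

* If $W$ is a negative definite cobordism with $\partial W=Y\sqcup-Y'$, then $r_0(Y')\le r_0(Y)$. This includes rational homology cobordisms, under which $r_0$ is therefore invariant.
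* That inequality is strict if $W$ is simply connected and $r_0(Y)<\infty$.
* $r_0(Y\#Y')\ge\min\{r_0(Y),r_0(Y')\}$.
* $r_0(S^3)=\infty$ and $r_0(-P)=1/120$.

Since $Y_n$ bounds a negative definite manifold, $r_0(Y_n)=\infty$. The cobordism in (1) gives $r_0(-Y_1)\le r_0(-P)<\infty$.

By Lemma 1, $Y_n$ is $(-1/n)$-surgery on every component of $L$. Attach a $(-1)$-framed 2-handle along a further parallel copy of each component. This gives a negative definite cobordism $W_n$ from $Y_n$ to $Y_{n+1}$. If $m_i$ and $\lambda_i$ are the meridians and longitudes of $L$, then
$$\pi_1(W_n)=\pi_1(S^3\setminus L)/\langle\!\langle m_i^{-1}\lambda_i^n,\ \lambda_i\rangle\!\rangle=1.$$
It follows that
$$\infty>r_0(-Y_1)>r_0(-Y_2)>\cdots. \tag{13}$$

Suppose that $\sum_{n\le j}a_nC_{r,n}$ is slice in a rational homology ball $B$, with $a_j\ne0$. After taking inverses we may assume $a_j>0$. Choose $q>3r$ to be a prime not dividing $|H_1(B;\mathbb Z)|$. By Lemma 6 with $g=0$, the connected sum $\sum a_nY_n$ bounds a rational homology ball. So $-Y_j$ is rationally homology cobordant to
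$$(a_j-1)Y_j+\sum_{n<j}a_nY_n.$$
Every summand here is either some $Y_n$, or some $-Y_n$ with $n<j$. By (13) and $r_0(Y_n)=\infty$, each has $r_0$ strictly greater than $r_0(-Y_j)$. The same then holds for their connected sum, including the empty sum $S^3$. This contradicts the invariance of $r_0$. ∎
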